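\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\RR}{\mathfrak{R}}

\title{Characterization of Prym Varieties by Quadrisecants\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
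We solve the Schottky problem for Prym varieties over any algebraically closed field of characteristic different from $2$. An indecomposable principally polarized abelian variety is the Prym variety of an irreducible double cover, \'etale or nodal in the sense of Beauville, if and only if its Kummer variety has a symmetric pair of quadrisecant planes satisfying two explicit conditions of general position. For a simple abelian variety, both conditions follow if one of the four points defining the pair has infinite order. An example shows that the conditions cannot both be omitted, even over the complex numbers. In characteristic $2$, the same hypotheses give an isogeny onto the Prym variety of a separable double cover.
\end{abstract}

\noindent{\large\bf Introduction}
\vskip 10pt

{\bf 1}. The Schottky problem for Prym varieties asks how to recognize them among all principally polarized abelian varieties. Over the complex numbers, Fay \cite{fay} and Beauville--Debarre \cite{bd87} found that the Kummer variety of a Prym variety has a four-dimensional family of quadrisecant planes. Debarre \cite{debarre92} studied the converse starting from a one-dimensional family of such planes. After Krichever's proof \cite{krichever} of the trisecant conjecture for Jacobians, Grushevsky and Krichever \cite{gk} gave a criterion which uses only two quadrisecants, forming what they call a symmetric pair.

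Prym varieties are algebraic objects. Mumford \cite{mumford74} and Beauville \cite{beauville} developed their theory in all characteristics except $2$, and the remaining case was treated by Achter--Casalaina-Martin \cite{acm} and Ciurca \cite{ciurca}. The paper \cite{acm} also extends Welters' criterion to arbitrary fields; there one must be given a curve mapping to the abelian variety. The method of \cite{gk} is complex analytic, and we know of no earlier characterization of Prym varieties by secants in positive characteristic. Theorem \ref{main} gives one in every odd characteristic.

{\bf 2}. The result is also new over the complex numbers. Theorem 1.1 and Corollary 1.2 of the preprint version of \cite{gk} assume only that the four points defining the pair are distinct and not of order two. Example \ref{counter} shows that this is not sufficient in dimension at least $7$. We give sufficient conditions which hold for a general symmetric pair on each Prym variety under consideration, so that we obtain an equivalence.

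{\bf 3}. As in \cite{krichever} and \cite{gk}, we read the secant relations as linear difference equations, and construct a formal solution by matching polar parts along the theta divisor. The possible failure of such a construction in codimension two is familiar from Shiota \cite{shiota}, and Debarre \cite{debarre97} used a density hypothesis in the corresponding problem for trisecants. Our construction uses no differential hierarchy and no division by integers: the polar parts match because of a linear algebra lemma on an octahedron. We find the class of the resulting curve in the manner of Gunning \cite{gunning}. To identify the abelian variety, we prove a discrete bilinear identity of the kind introduced in \cite{djkm}, and combine it with a quadratic form defined by residues, as in Mumford \cite{mumford71} and, for characteristic $2$, in \cite{ciurca}.

{\bf 4}. Section \ref{s1} contains the statements, and Section \ref{s2} proves that Prym varieties satisfy our conditions. The other direction occupies the rest of the paper. We set up the difference equations in Section \ref{s3} and solve them formally in Section \ref{s4}. The curve is constructed in Section \ref{s5} and the bilinear identity is proved in Section \ref{s6}. Section \ref{s7} identifies the abelian variety.

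{\bf 5}. Throughout, $k$ is an algebraically closed field, of any characteristic unless we say otherwise. Automorphisms of abelian varieties preserve the origin.

\tableofcontents

\section{Statement of the main theorem}\label{s1}

Let $(X,\Theta)$ be an indecomposable principally polarized abelian variety of dimension $g\geq2$ over $k$. The divisor $\Theta$ is reduced and irreducible, and we choose it symmetric. We write $T_a$ for the translation by $a$, and $\Theta_a=T_a^*\Theta$. A point of $X$ is called {\it generating} if its multiples are Zariski dense. If $a$ is generating, so is $2a$.

We say that four linearly equivalent effective divisors are {\it strictly dependent} if the sections defining them satisfy a linear relation with four non-zero coefficients.

\begin{definition}
A quadruple $(p_1,p_2,p_3,p_4)$ of points of $X$ is a {\it quadrisecant quadruple} if the eight points $\pm p_i$ are distinct and the divisors
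\begin{equation}\label{quad}
\Theta+\Theta_{p_1+p_2+p_3+p},\quad
\Theta_{p_2+p_3}+\Theta_{p_1+p},\quad
\Theta_{p_1+p_3}+\Theta_{p_2+p},\quad
\Theta_{p_1+p_2}+\Theta_{p_3+p}
\end{equation}
are strictly dependent both for $p=p_4$ and for $p=-p_4$.
\end{definition}

After a common translation, the divisors (\ref{quad}) are the images of points $b=\frac12(\pm p_1\pm p_2\pm p_3\pm p_4)$ under the Kummer map $b\mapsto\Theta_b+\Theta_{-b}\in|2\Theta|$. The number of minus signs is even for $p=p_4$ and odd for $p=-p_4$. This is the symmetric pair of quadrisecants of \cite{gk}. In particular, the definition is invariant under permutations and sign changes of the $p_i$.

\begin{definition}\label{prym}
Suppose that $\operatorname{char}k\neq2$. An {\it irreducible Beauville curve} is an irreducible projective curve $N'$ with at most nodes, together with an involution $\sigma$ whose fixed points are exactly the nodes and which preserves both branches at each node. The smooth case is that of an \'etale double cover.
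\end{definition}

Let such a curve have arithmetic genus $2g+1$ and normalization $N$. By \cite{mumford74} and \cite[\S3]{beauville}, the group $(1-\sigma)\Pic^0(N')$ is an abelian variety of dimension $g$, and the canonical polarization of $\Pic^0(N)$ pulls back on it to twice a principal polarization. With this principal polarization it is the {\it Prym variety} of $(N',\sigma)$.

We consider two conditions on a quadrisecant quadruple.
\begin{itemize}
\item[(A)] The intersection of the divisors $\Theta_{i(p_2+p_3)+j(p_2-p_3)}$, for all $i,j\in\ZZ$, has no component of codimension at most $2$ in $X$.
\item[(B)] There is no automorphism $\iota\neq\pm1$ of $(X,\Theta)$ such that $\iota^2=1$ and $\iota(2p_i)\in\{2p_i,-2p_i\}$ for $i=1,2,3$.
\end{itemize}

\begin{theorem}\label{main}
{\rm(1)} Suppose that $\operatorname{char}k\neq2$. Then $(X,\Theta)$ is the Prym variety of an irreducible Beauville curve if and only if it has a quadrisecant quadruple satisfying {\rm(A)} and {\rm(B)}.

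{\rm(2)} In any characteristic, suppose that $(X,\Theta)$ has such a quadruple. Then there are a smooth irreducible projective curve $N$, an involution $\sigma\neq1$ of $N$, and an isogeny $X\to(1-\sigma)\Pic^0(N)$ under which the canonical polarization of $\Pic^0(N)$ pulls back to $2\Theta$.
\end{theorem}

\begin{corollary}
Suppose that $\operatorname{char}k\neq2$ and that $(p_1,p_2,p_3,p_4)$ is a quadrisecant quadruple. Then $(X,\Theta)$ is the Prym variety of an irreducible Beauville curve in each of the following cases.
\begin{itemize}
\item[\rm(i)] One of the $p_i$ is generating; for instance, $X$ is simple and one of the $p_i$ has infinite order.
\item[\rm(ii)] The only automorphisms of $(X,\Theta)$ with square $1$ are $\pm1$, and the scheme $\Theta\cap\Theta_{p_2+p_3}$ is integral.
\end{itemize}
\end{corollary}

\begin{proof}
In case (i) we may assume that $p_2$ is generating. The intersection in (A) is invariant under $T_{2p_2}$, hence empty, and (B) is clear. In case (ii), if (A) failed, then $\Theta_{p_2-p_3}$ would contain the scheme $\Theta\cap\Theta_{p_2+p_3}$. Since $H^1(X,\OO(-\Theta_a))=0$ for all $a$, the Koszul resolution of this scheme shows that the only translates of $\Theta$ containing it are $\Theta$ and $\Theta_{p_2+p_3}$. This contradicts $p_2\neq p_3$ and $2p_3\neq0$.
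\end{proof}

\begin{example}\label{counter}
Let $\operatorname{char}k\neq2$ and $g\geq7$. Take an elliptic curve $E$ with its polarization of degree $2$, and an abelian variety $Y$ of dimension $g-1$ with a polarization of type $(1,\dots,1,2)$. Divide $E\times Y$ by the graph of an isomorphism between the kernels of the two polarizations. We get a principally polarized abelian variety $(X,\Theta)$ containing $E$, with $\Theta\cdot E=2$. Such varieties occur in the work of Beauville and Debarre \cite{bd86}. They form a family of dimension $1+g(g-1)/2$, whose general member is indecomposable because the generic $Y$ is simple. As $1+g(g-1)/2>3g$, the general member is not in the closure of the Prym locus.

Nevertheless, any $p_1,\dots,p_4\in E$ with $\pm p_i$ distinct form a quadrisecant quadruple. Indeed, the Kummer map is the map defined by $|2\Theta|$, and all sections of $\OO(2\Theta)$ are even. Their restrictions to $E$ therefore lie in the span of $1,x,x^2$ in $H^0(E,\OO(4\cdot0))$, where $x$ is a Weierstrass coordinate. On this space, the evaluations at four points with distinct values of $x$ satisfy a relation with non-zero coefficients.
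\end{example}

\begin{remark}
(1) In characteristic $2$ we prove only part (2) of the theorem. If $\sigma$ has no fixed point, the isogeny there is an isomorphism, since the polarization induced on $(1-\sigma)\Pic^0(N)$ is twice a principal one (\cite[Theorem A]{acm}, \cite{ciurca}).

(2) We do not decide whether (A) is needed when $X$ is simple and all the $p_i$ are torsion points.
\end{remark}

We shall use the following standard fact. If $k'\supset k$ is algebraically closed, then the endomorphisms and the reduced closed subgroups of $X_{k'}$ are defined over $k$.

\section{Quadrisecants of Prym varieties}\label{s2}

We prove the ``only if'' part of Theorem \ref{main}(1). Let $(X,\Theta)$ be the Prym variety of an irreducible Beauville curve $(N',\sigma)$, with smooth locus $N^\circ$. For $P\in N^\circ$, let $\delta(P)$ be the class of $P-\sigma P$. Then $\delta(P)+\delta(Q)=(1-\sigma)(P-\sigma Q)$ lies in $X$. Fix $P_0\in N^\circ$ and $c\in X$ with $2c=2\delta(P_0)$, and put $\pi(P)=\delta(P)+\delta(P_0)-c$. We have
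\[
\pi(P)+\pi(Q)=\delta(P)+\delta(Q),\qquad \pi(\sigma P)=-\pi(P),
\]
and the differences $\pi(P)-\pi(Q)$ generate $X$.

\begin{proposition}
For general $P_1,\dots,P_4\in N^\circ$, the points $p_i=\pi(P_i)$ form a quadrisecant quadruple satisfying {\rm(A)} and {\rm(B)}.
\end{proposition}

\begin{proof}
The divisors (\ref{quad}) for $p=p_4$ involve only the classes $\delta(P_i)+\delta(P_j)$. The quadrisecant identity of \cite{fay} and \cite{bd87} says that they are linearly dependent, for all $P_i$, when $N'$ is smooth and $k$ has characteristic $0$.

In general, $(N',\sigma)$ is the special fibre of a family over a complete discrete valuation ring, whose generic fibre is an \'etale double cover in characteristic $0$. Indeed, the fixed locus of $\sigma$ in the versal deformation of $N'$ (over the Witt ring, if $\operatorname{char}k>0$) is smooth because $2$ is invertible, and the smoothing parameters of the nodes are invariant. The Prym varieties of the fibres form a principally polarized abelian scheme \cite[\S6]{beauville}. The $P_i$ lift to sections, and linear dependence is a closed condition. Hence the identity holds for $N'$.

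Applying $\sigma$ to two of the $P_i$ permutes the four divisors, up to a common translation, and these permutations act transitively. So, at the generic point of $(N^\circ)^4$, if one coefficient vanished in every relation, then all coefficients would. It follows that the divisors are strictly dependent for general $P_i$. Replacing $P_4$ by $\sigma P_4$ gives the case $p=-p_4$. The points $\pm p_i$ are distinct in general.

At the generic point of $(N^\circ)^2$, the closure of the group generated by $p_2+p_3$ is defined over $k$. It therefore contains $\pi(N^\circ)+\pi(N^\circ)$, and is $X$. Thus finitely many of the $\Theta_{i(p_2+p_3)}$ have empty intersection. This is an open condition, and it implies (A). Finally, $(X,\Theta)$ has finitely many automorphisms, and $2\pi(N^\circ)$ is in no proper closed subgroup. This gives (B).
\end{proof}

\section{The tau function and the linear system}\label{s3}

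From now on, $(p_1,p_2,p_3,p_4)$ is a quadrisecant quadruple satisfying (A).

Let $L=\OO(\Theta)$, rigidified at the origin, and let $\theta$ be a non-zero section. Let $\PP$ be the Poincar\'e bundle on $X\times X$ defined by $L$. For points $a,b$ of $X$ with values in a scheme, we denote the pull-backs by $L(a)$ and $\PP(a,b)$. Omitting tensor signs, we have canonical isomorphisms
\begin{equation}\label{cube}
\begin{gathered}
L(a+b)=L(a)L(b)\PP(a,b),\qquad L(-a)=L(a),\\
\PP(a+a',b)=\PP(a,b)\PP(a',b),\qquad \PP(a,b)=\PP(b,a).
\end{gathered}
\end{equation}
Every diagram formed from them commutes, because an isomorphism of rigidified line bundles on a power of $X$ is unique.

Let $e_1,e_2,e_3$ be the standard basis of $\ZZ^3$, and put $\bar n=n_1p_1+n_2p_2+n_3p_3$ for $n\in\ZZ^3$. We call $n$ {\it even} if $n_1+n_2+n_3$ is even, and denote by $\varLambda$ the lattice of even points. Choose generators of the lines $L(p_i)$ for $i\leq3$ and $\PP(p_i,p_j)$ for $i<j\leq3$. They trivialize all $L(\bar n)$ and $\PP(\bar n,\bar m)$, compatibly with (\ref{cube}). With $z$ the variable point of $X$, we define the {\it tau function}
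\[
\tau(n)=\theta(z+\bar n)\qquad(n\in\ZZ^3),
\]
a section of $L(z)\PP(z,\bar n)$.

Let $\GG$ be the variety of pairs $y=(p,\lambda)$, where $p\in X$ and $\lambda$ assigns to each $n\in\varLambda$ a generator $\lambda(n)$ of $\PP(\bar n,p)^{-1}$, with $\lambda(n+m)=\lambda(n)\lambda(m)$. It is a smooth algebraic group, an extension of $X$ by a torus of dimension $3$, and $y^{-1}=(-p,\lambda^{-1})$. For a point $y$ of $\GG$ with values in any $k$-algebra, put
\[
\psi_y(n)=\lambda(n)\,\theta(z+\bar n+p)\qquad(n\in\varLambda),
\]
a section of $L(z+p)\PP(z,\bar n)$. For $l\in\varLambda$ we have
\begin{equation}\label{shift}
T_{\bar l}^*\tau(n)=\tau(n+l),\qquad \lambda(l)\,T_{\bar l}^*\psi_y(n)=\psi_y(n+l).
\end{equation}

A {\it cube} is a set $C=c+\{0,1\}^3$ with $c\in\ZZ^3$. For $n\in C$, let $n^*$ be the opposite vertex. Let $S\subset\GG$ be the closed subscheme defined by
\begin{equation}\label{system}
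\sum_{n\in C\cap\varLambda}\psi_y(n)\,\tau(n^*)=0\qquad\text{for all cubes }C.
\end{equation}
The four terms are sections of the same line bundle. There are two classes of cubes modulo $\varLambda$, so by (\ref{shift}) there are really only two equations.

\begin{example}
For $C=\{0,1\}^3$, the equation is
\[
\psi_y(000)\tau(111)+\psi_y(110)\tau(001)+\psi_y(101)\tau(010)+\psi_y(011)\tau(100)=0.
\]
\end{example}

\begin{lemma}\label{gauge}
{\rm(1)} If $(p,\lambda)$ is a point of $S$ over a field, then the divisors {\rm(\ref{quad})} are strictly dependent for $p$ and for $-p$.

{\rm(2)} The scheme $S$ is stable under $y\mapsto y^{-1}$.

{\rm(3)} The generators of the $\PP(p_i,p_j)$ can be chosen so that $S$ has a $k$-point $y_0$ over $p_4$.
\end{lemma}

\begin{proof}
(1) The divisors of the terms of the two equations are translates of (\ref{quad}) for $p$ and for $-p$.

(2) Substitute $z+p_1-p$ for $z$ in (\ref{system}). As $n$ runs through $C\cap\varLambda$, the point $m=n^*+e_1$ runs through the even vertices of $C+e_1$. The term of index $n$ becomes $\lambda(n)\,\theta(z+\bar m-p)\,\theta(z+\overline{m^*})$. We have $\lambda(n)=\lambda(n+m)\lambda(m)^{-1}$, and $n+m$ is the same for all four terms. So we get the equation of $C+e_1$ for $y^{-1}$.

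(3) Choose also generators of the three lines $\PP(p_i,p_4)$, and let $\lambda$ be given by their inverses. By hypothesis, the two equations hold after inserting non-zero constants in front of their eight terms. Index these terms by $s\in\{\pm1\}^4$ with $s_4=1$ and $(s_1,s_2,s_3)=n-n^*$. The product $s_1s_2s_3s_4$ tells to which equation a term belongs.

Divide the generator of $\PP(p_i,p_j)$ by $c_{ij}\in k^\times$, for $i<j\leq4$. Up to a common factor in each equation, this multiplies the term $s$ by $\prod_{s_i=s_j}c_{ij}$. We thus have a homomorphism $\mathbb{G}_m^6\to(\mathbb{G}_m^4/\mathbb{G}_m)^2$. It is injective on cocharacters, since a function $\sum_{i<j}\gamma_{ij}s_is_j$ on $\{\pm1\}^4$ which depends only on $s_1s_2s_3s_4$ has all $\gamma_{ij}=0$. Both tori have dimension $6$, so it is surjective, and the constants can be removed.
\end{proof}

We fix generators as in (3).

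\section{The formal solution}\label{s4}

Let $e$ be one of the six vectors $\pm e_i$. The lattice $H_e=\{n\in\varLambda\mid n\cdot e=0\}$ is generated by its four shortest vectors, which we call its {\it roots}. For $e=e_1$ they are $\pm e_2\pm e_3$. Note that $\bar h\neq0$ for every root $h$.

Given a cube $C$, let $a,b$ be its two even vertices with the smaller value of $n\cdot e$, and let $c,d$ be the other two. For a $k$-algebra $R$, a point $y\in\GG(R)$ and $t\in R$, put
\begin{equation}\label{E}
\begin{aligned}
E^e_C(y,t)={}&\psi_y(a)\tau(b+e)+\psi_y(b)\tau(a+e)\\
&+t\big(\psi_y(c)\tau(d-e)+\psi_y(d)\tau(c-e)\big).
\end{aligned}
\end{equation}
If $t$ is invertible, these all vanish if and only if $(p,\,n\mapsto t^{n\cdot e}\lambda(n))$ lies in $S$. We first treat $t=0$.

\begin{lemma}\label{zero}
Let $R$ be an Artinian local $k$-algebra with residue field $k$. Then $E^e_C(y,0)=0$ for all $C$ if and only if $p=\bar e$ and $\psi_y(n)=\chi(n)\tau(n+e)$, where $\chi:\varLambda\to R^\times$ is a character equal to $-1$ on the roots of $H_e$.
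\end{lemma}

\begin{proof}
The equation gives an equality of relative divisors
\[
\Theta_{\bar a+p}+\Theta_{\bar b+\bar e}=\Theta_{\bar b+p}+\Theta_{\bar a+\bar e}.
\]
Since $\Theta$ is integral and $\bar a\neq\bar b$, we get $p=\bar e$ on the closed fibre. Then $\Theta_{\bar a+p}$ and $\Theta_{\bar a+\bar e}$ agree outside $\Theta_{\bar b+\bar e}$. They have no embedded points, so they are equal. The polarization is principal, hence $p=\bar e$. For $p=\bar e$, the family $\lambda$ differs from our fixed trivializations by a character $\chi$, and the equation reads $\chi(a)+\chi(b)=0$.
\end{proof}

Next we restrict (\ref{system}) to a translate of $\Theta$. Let $o\in\ZZ^3$ be odd, and let $\kappa$ be the function field of $\Theta_{\bar o}$. We trivialize $L(z)$ and the $\PP(z,p_i)$ at the generic point of $\Theta_{\bar o}$, so that each $\tau(n)$ has a value in $\kappa$. The six points $o\pm e_i$ are the vertices of an octahedron, whose faces $\{o+a,o+b,o+c\}$ correspond to the eight cubes containing $o$. Since $\tau(o)=0$ in $\kappa$, the equation of such a cube becomes the {\it face equation}
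\begin{equation}\label{face}
x(o+a)\tau(o+b+c)+x(o+b)\tau(o+c+a)+x(o+c)\tau(o+a+b)=0.
\end{equation}
Its three coefficients are non-zero.

\begin{lemma}\label{octa}
Let $x$ be a function on the vertices other than $o-e_1$, with values in a $\kappa$-vector space. If $x$ satisfies the four face equations containing $o+e_1$, then it extends to a solution of all eight.
\end{lemma}

\begin{proof}
We may assume that the values lie in $\kappa$. For a vertex $o+e$, consider the four face equations containing it. A solution of these, which we call a solution {\it around} $o+e$, is determined by its values at $o+e$ and at any one adjacent vertex.

We claim that these two values can be prescribed freely. The restriction of $\psi_{y_0}$ is a solution, and it is non-zero at $o+e$ because $\bar e+p_4\neq0$. A second solution is given by $x(o+e)=0$ and $x(n)=\pm\tau(n+e)$ at the four adjacent vertices, with alternating signs. This proves the claim.

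Now let $n$ be one of $o\pm e_2$, $o\pm e_3$. Let $x_n$ be the solution around $n$ which agrees with $x$ at $n$ and at $o+e_1$. By the two faces containing these two vertices, $x_n$ agrees with $x$ wherever both are defined. If $n$ and $n'$ are adjacent, the face $\{n,n',o-e_1\}$ gives $x_n(o-e_1)=x_{n'}(o-e_1)$. This common value is the required extension.
\end{proof}

\begin{proposition}\label{formal}
There is $y\in\GG(k[[t]])$ such that $E^{e_1}_C(y,t)=0$ for all $C$.
\end{proposition}

\begin{proof}
Lemma \ref{zero} gives a solution modulo $t$. Suppose that we have one modulo $t^m$, where $m\geq1$. Lift it arbitrarily to $y\in\GG(k[t]/t^{m+1})$, and write $E^{e_1}_C(y,t)=t^m\varepsilon_C$. For a root $h$ of $H_{e_1}$, let $C_h$ be the cube with $\{a,b\}=\{0,h\}$ in (\ref{E}). Put $D=\Theta_{p_1}$, $D_h=T_{\bar h}^*D$ and
\[
f_h=-\frac{\varepsilon_{C_h}}{\tau(e_1)\,\tau(h+e_1)}\in k(X).
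\]
This function has at most simple poles along $D$ and $D_h$, and no other poles. From $C_{-h}+h=C_h$, (\ref{shift}) and $\chi(h)=-1$ we get
\begin{equation}\label{anti}
f_h=-T_{\bar h}^*f_{-h}.
\end{equation}

{\it The polar part of $f_h$ along $D$ is independent of $h$.} Take $o=e_1$, and trivialize $L(z+p)$ at the generic point of $D$. Define elements of $\kappa[t]/t^{m+1}$ by
\[
x(o+e_1)=t^2\psi_y(o+e_1),\qquad x(n)=t\,\psi_y(n)\quad(n=o\pm e_2,\ o\pm e_3).
\]
The left side of each face equation containing $o+e_1$ is the restriction of some $tE^{e_1}_C(y,t)$, and so is zero. Lemma \ref{octa} provides a value $x(0)$ satisfying the other four. Subtracting these from (\ref{E}), we obtain
\[
t^m\varepsilon_{C_h}=\big(\psi_y(0)-x(0)\big)\,\tau(h+e_1)\qquad\text{in }\kappa[t]/t^{m+1},
\]
which proves the assertion. Denote the common polar part by $\rho$. It is a rational section of $\OO(D)|_D$. By (\ref{anti}), the polar part of $f_h$ along $D_h$ is $-T_{\bar h}^*\rho$.

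{\it The section $\rho$ is regular.} Let $\Sigma$ be the finite set of points $\xi\in D$, of codimension $2$ in $X$, at which $\rho$ is not regular. Regularity at $\xi$ means that some rational function on $X$ has polar part $\rho$ along $D$ and no other pole through $\xi$. Suppose that $\xi\in\Sigma$ and $\xi+\bar h\notin\Sigma$. Take such a function $\varphi$ for the point $\xi+\bar h$, or $\varphi=0$ if this point is not on $D$. Then $f_h+T_{\bar h}^*\varphi$ shows that $\rho$ is regular at $\xi$, a contradiction. Thus $\Sigma$ is stable under translation by $\bar h$ for all $h\in H_{e_1}$. By (A) it is empty. As $D$ is Cohen--Macaulay, $\rho$ is regular everywhere.

{\it Correction of the lift.} We have $H^0(D,\OO(D)|_D)\simeq H^1(X,\OO_X)\simeq\operatorname{Lie}X$, because the polarization is principal. So $\rho$ is the polar part of $\partial\theta_D/\theta_D$ for an invariant vector field $\partial$, where $\theta_D$ is a local equation of $D$. Dividing (\ref{E}) by $\psi_y(h)\tau(e_1)$, we find
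\[
t^mf_h=r_h+1+t(\cdots),\qquad
r_h=\frac{\psi_y(0)\,\tau(h+e_1)}{\psi_y(h)\,\tau(e_1)}\equiv-1\pmod t .
\]
A change of $y$ of order $t^m$ does not affect the term $t(\cdots)$. Make such a change which moves $p$ by $t^m\partial$. The divisor of $r_h$ is $\Theta_p-\Theta_{p+\bar h}+D_h-D$. Hence $r_h$ is multiplied by $1+t^m\varphi_h$, where $\varphi_h$ has the same polar parts as $f_h$. So $f_h$ is replaced by $f_h-\varphi_h$, which has no poles and is a constant $c_h$.

The two vectors $h=e_2\pm e_3$ are part of a basis of $\varLambda$. Multiplying $\lambda(h)$ by $1-c_ht^m$ for these two vectors makes both $f_h$ vanish. The two cubes $C_h$ represent the two classes modulo $\varLambda$, so we have a solution modulo $t^{m+1}$ lifting the given one.
\end{proof}

\section{The spectral curve}\label{s5}

\begin{proposition}\label{curve}
There are a smooth irreducible projective curve $N$, an involution $\sigma$ of $N$, a point $y=(\pi,\lambda)\in S(k(N))$, a set $I\subset\{1,2,3\}$ containing $1$, and points $Q_i\in N$ for $i\in I$, with the following properties.
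\begin{itemize}
\item[\rm(1)] $\sigma^*y=y^{-1}$. In particular, the morphism $\pi:N\to X$ satisfies $\pi\sigma=-\pi$.
\item[\rm(2)] $\pi(Q_i)=p_i$, and the divisor of $\lambda(n)$ is $\sum_{i\in I}n_i(Q_i-\sigma Q_i)$.
\item[\rm(3)] In a local parameter $t$ at $Q_i$,
\[
\begin{aligned}
\psi_y(n)&=t^{n_i}\big(\chi_i(n)\tau(n+e_i)+O(t)\big),\\
\psi_{y^{-1}}(n)&=t^{-n_i}\big(\chi_i(n)^{-1}\tau(n-e_i)+O(t)\big),
\end{aligned}
\]
where $\chi_i:\varLambda\to k^\times$ is a character equal to $-1$ on the roots of $H_{e_i}$.
\end{itemize}
\end{proposition}

Note that the points $Q_i$, $\sigma Q_i$ are then distinct, that $\sigma\neq1$, and that $\pi$ is not constant.

\begin{proof}
For $e=\pm e_i$, complete a basis of $H_e$ to a basis of $\varLambda$ by a vector $w$ with $w\cdot e=1$. Let $\GG_e\supset\GG$ be the variety obtained by allowing $\lambda(w)$ to vanish. The equations (\ref{system}) for the cubes in $0\leq n\cdot e\leq1$ make sense on $\GG_e$. They define a closed subscheme $S_e$ with $S_e\cap\GG=S$. If we write locally $\lambda(w)$ as $t$ times a generator, they take the form $E_C^e=0$.

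By Lemma \ref{zero}, the divisor $t=0$ meets $S_e$ in one reduced point $\infty_e$, which lies over $\bar e$. So $t$ generates the maximal ideal of $S_e$ at $\infty_e$. Consequently, either $\infty_e$ is isolated in $S_e$, or $S_e$ is a smooth curve there with local parameter $t$. For $e=e_1$ the second case holds, by Proposition \ref{formal}. Let $\Gamma\subset S$ be the irreducible curve whose closure passes through $\infty_{e_1}$. Let $N$ be its smooth projective model and $y$ its generic point.

For $Q\in N(k)$, write $\ord_Q\lambda(n)=\nu\cdot n$ with $\nu\in\mathbb{Q}^3$. This is also the order of $\psi_y(n)$ along $X\times\{Q\}$. Take a cube on which $\nu\cdot n$ attains its minimum at an even vertex. At the other three even vertices the value is larger by $|\nu_i|+|\nu_j|$, $i<j$. By (\ref{system}) the minimum occurs at least twice, so two coordinates of $\nu$ vanish.

Thus either $\nu=0$, or $\nu=ce$ with $e=\pm e_i$ and $c$ a positive integer. In the latter case $Q$ maps to $\infty_e$, and we call $e$ an {\it end} of $\Gamma$. The local description of $S_e$ shows that $c=1$, that $Q$ is determined by $e$, and that $\Gamma$ is the only curve in $S$ with the end $e$.

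Each $\lambda(n)$ is a rational section of a line bundle of degree $0$. So the ends add up to zero, that is, they occur in pairs $\pm e_i$. Let $I$ be the set of these $i$, and let $Q_i$ be the point over $\infty_{e_i}$. The curve $\Gamma^{-1}$ lies in $S$ and has the end $-e_1$, so it equals $\Gamma$. Inversion therefore induces $\sigma$. This gives (1) and (2), and (3) follows from Lemma \ref{zero}.
\end{proof}

Let $J=\Pic^0(N)$. Let $u:J\to X$ be the homomorphism induced by $\pi$, and let $v:X\to J$ be its transpose $a\mapsto\PP(a,\pi)^{-1}$. The endomorphism $\alpha=uv$ is non-zero and is fixed by the Rosati involution. It describes, in terms of $\Theta$, the pull-back by $v$ of the canonical polarization of $J$. We also have Matsusaka's formula $\operatorname{tr}\alpha=2\deg\pi^*L$ \cite{matsusaka}, where $\operatorname{tr}1=2g$. Proposition \ref{curve}(2) gives
\begin{equation}\label{alpha}
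\alpha(\bar n)=2\sum_{i\in I}n_ip_i\qquad(n\in\varLambda).
\end{equation}
The next lemma is the only place where (B) is used.

\begin{lemma}\label{generic}
Suppose that {\rm(B)} also holds. Then, over some algebraically closed extension of $k$, there is a quadrisecant quadruple whose first two points are generating.
\end{lemma}

\begin{proof}
Let $X_0=u(J)$. It contains all points $2\pi(P)=\pi(P)-\pi(\sigma P)$, and in particular $2p_1$. Over an algebraic closure of $k(N)$, let $p$ be the image of the generic point of $N$. It is not defined over $k$, so $(p_1,p_2,p_3,p)$ is a quadrisecant quadruple by Lemma \ref{gauge}(1). The closure of $\ZZ\cdot2p$ is defined over $k$. Hence it contains $2\pi(N)$, and it equals $X_0$.

The quadruple $(p,p_2,p_3,p_1)$ again satisfies (A), so we can repeat the whole construction with it. The new $X_0$ contains $2p$, and hence the old $X_0$. After finitely many repetitions $X_0$ stops growing. We then have a quadruple $(p_1',p_2,p_3,p_4')$ for which $X_0$ is the closure of $\ZZ\cdot2p_1'$ and contains the original point $2p_1$.

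For this quadruple, (\ref{alpha}) shows that $\alpha=2$ on $X_0$. The image of $\alpha$ lies in $X_0$, so $\alpha^2=2\alpha$. Thus $\iota=\alpha-1$ has square $1$ and is fixed by the Rosati involution, so it is an automorphism of $(X,\Theta)$. It is not $-1$, it fixes $2p_1$, and by (\ref{alpha}) it maps $2p_i$ to $\pm2p_i$ for $i=2,3$. By (B) we have $\iota=1$, and so $X_0=X$. Therefore $p_1'$ is generating, and so is the image $p'$ of the generic point of the last curve. The quadruple $(p_1',p',p_3,p_2)$ has the required property.
\end{proof}

We now enlarge $k$ and {\it assume that $p_1$ and $p_2$ are generating}; then (A) holds. We return to the original field at the end of Section \ref{s7}. By (\ref{alpha}) for $n=2e_1$, we have $\alpha=2$. If $i\notin I$, then (\ref{alpha}) for $n=e_1+e_i$ gives $2p_i=0$, which is false. Hence
\begin{equation}\label{class}
\alpha=2,\qquad I=\{1,2,3\},\qquad \deg\pi^*L=2g.
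\end{equation}

\section{The bilinear identity}\label{s6}

Let $\sA=L(\pi)L(-\pi)$. This is a line bundle of degree $4g$ on $N$, on which $\sigma$ acts by exchanging the factors. For $n,m\in\varLambda$ put
\[
F(n,m)=\psi_y(n)\,\psi_{y^{-1}}(m).
\]
It is a rational section of $\sA$ with coefficients in $H^0(X,L(z)^2\PP(z,\bar n+\bar m))$. By (\ref{shift}), $T_{\bar l}^*F(n,m)=F(n+l,m+l)$ for $l\in\varLambda$. At $Q_i$, in a local trivialization of $\sA$, we have
\begin{equation}\label{lead}
F(n,m)=t^{n_i-m_i}\big(\chi_i(n-m)\,\tau(n+e_i)\,\tau(m-e_i)+O(t)\big).
\end{equation}
We call a pair $(n,m)$ {\it narrow} if $|n_2-m_2|\leq1$ and $|n_3-m_3|\leq1$.

\begin{proposition}\label{bilinear}
For $i=1,2,3$ there is a formal section $\Omega_i$ of $\omega_N\otimes\sA^{-1}$ at $Q_i$, regular and non-zero at $Q_i$, such that
\[
G(n,m)=\sum_{i=1}^3\Res_{Q_i}\big(F(n,m)+F(m,n)\big)\Omega_i
\]
vanishes for all narrow pairs.
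\end{proposition}

\begin{proof}
For any choice of the $\Omega_i$, the function $G$ is symmetric and satisfies the equations (\ref{system}) in each variable. Its $i$-th term vanishes if $n_i=m_i$.

We start with $\Omega_1=0$, $\Omega_2=c_2\,dt$ and $\Omega_3=c_3\,dt$. Consider a narrow pair with $n_1=m_1$. Apart from $n=m$, we may assume by symmetry that $m-n=e_2\pm e_3$. We have $\chi_2(2e_3)=\chi_3(2e_2)=1$, as these vectors are sums of two roots. So (\ref{lead}) gives, for both signs,
\[
G(n,m)=\big(c_2\chi_2(-e_2-e_3)+c_3\chi_3(-e_2-e_3)\big)\,\tau(n+e_2)\,\tau(n\pm e_3).
\]
We choose $c_2,c_3\in k^\times$ so that this is zero.

Let $j\geq1$, and suppose that $G$ vanishes on the narrow pairs with $|n_1-m_1|<j$. For the narrow pairs with $m_1-n_1=j$, put
\[
\gamma(n,m)=\frac{G(n,m)}{\chi_1(n-m)\,\tau(n+e_1)\,\tau(m-e_1)}\in k(X).
\]
Let $h$ be a root of $H_{e_1}$ such that $(n+h,m)$ is also narrow. Apply (\ref{system}) in the first variable to the cube containing $n$, $n+h$ and $n+e_1$. Its other two even vertices form narrow pairs with $m$, on which $G$ vanishes by induction. Hence
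\[
G(n,m)\,\tau(n+h+e_1)+G(n+h,m)\,\tau(n+e_1)=0.
\]
Since $\chi_1(h)=-1$, this means $\gamma(n+h,m)=\gamma(n,m)$. In the same way, the cube containing $m$, $m+h$ and $m-e_1$ gives $\gamma(n,m+h)=\gamma(n,m)$ if $(n,m+h)$ is narrow.

These moves connect all narrow pairs with given $n_1$ and $m_1$. Indeed, for fixed $m$, the possible values of $(n_2-m_2,n_3-m_3)$ are $(0,0),(\pm1,\pm1)$ if $j$ is even, and $(\pm1,0),(0,\pm1)$ if $j$ is odd. Each of these two sets is connected by the moves of $n$. Moreover, for every root $h$, some $n$ forms a narrow pair with both $m$ and $m+h$.

Now $T_{\bar l}^*\gamma(n,m)=\gamma(n+l,m+l)$ for $l\in\varLambda$. Taking $l=2e_2$, we see that $\gamma(n,m)$ is invariant under translation by the generating point $2p_2$. So it is a constant $\gamma\in k$. Taking $l$ arbitrary, we see that $\gamma$ does not depend on the pair. Replace $\Omega_1$ by $\Omega_1-\gamma t^{j-1}dt$. By (\ref{lead}), this makes $G$ vanish on the narrow pairs with $|n_1-m_1|=j$, and changes nothing when $|n_1-m_1|<j$.

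The induction defines $\Omega_1$. In the step $j=1$ we have $\gamma\neq0$, because only the second term contributes to $G(0,e_1+e_2)$. So $\Omega_1$ is non-zero at $Q_1$.
\end{proof}

\section{Completion of the proof}\label{s7}

Let $K=k(X)$, and regard $z$ as the generic point of $X$. Then $M=L(z+\pi)$ is a line bundle of degree $2g$ on $N_K$. Its Euler characteristic is
\[
d=2g+1-g_N,
\]
where $g_N$ is the genus of $N$. We trivialize the $K$-lines $L(z)$ and $\PP(z,p_i)$. Then $\psi(n)=\psi_y(n)$ is a rational section of $M$, we have $M\otimes\sigma^*M=\sA$, and $F(n,m)=\psi(n)\,\sigma^*\psi(m)$. At every $k$-point of $N$, the order of $\psi(n)$ is that of $\lambda(n)$.

Put $U=N_K\setminus\{Q_1,\sigma Q_1\}$ and $V=H^0(U,M)$. On $V$ we have the quadratic form
\[
q(f)=\Res_{Q_1}f\,\sigma^*\!f\,\Omega_1,
\]
whose polar form is
\[
\langle f,f'\rangle=\Res_{Q_1}f\,\sigma^*\!f'\,\Omega_1+\Res_{\sigma Q_1}f\,\sigma^*\!f'\,\sigma^*\Omega_1 .
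\]
For $j\in\ZZ$, let $\psi_j=\psi(j,0,0)$ if $j$ is even and $\psi_j=\psi(j,1,0)$ if $j$ is odd. Let $W$ be the intersection of $V$ with the $K$-span of the $\psi_j$.

\begin{lemma}\label{W}
The space $W$ has codimension at most $d$ in $V$, and $q$ vanishes on $W$.
\end{lemma}

\begin{proof}
The $2a+1$ sections $\psi_j$ with $|j|\leq a$ have distinct orders at $Q_1$, and lie in $H^0(M(aQ_1+a\,\sigma Q_1+\sigma Q_2))$. So $W$ meets $H^0(M(aQ_1+a\,\sigma Q_1))$ in dimension at least $2a$. The latter space has dimension $2a+d$ for large $a$. This proves the first assertion.

On the span of the $\psi_j$, consider the quadratic form $\sum_{i=1}^3\Res_{Q_i}f\,\sigma^*\!f\,\Omega_i$. It vanishes at each $\psi_j$, since $F(n,n)$ has no poles. Its polar form vanishes by Proposition \ref{bilinear}. So it is zero. For $f\in W$ the terms with $i=2,3$ vanish, and the remaining term is $q(f)$.
\end{proof}

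Let $\RR$ be the ramification divisor of the separable double cover $N\to N/\sigma$, defined by the different. Its support is the set of fixed points of $\sigma$, and lies in $U$.

\begin{proposition}\label{key}
The abelian variety $(1-\sigma)J$ has dimension $g$. The series $\Omega_1$ is the expansion of a rational section $\Omega$ of $\omega\otimes\sA^{-1}$ on $N_K$ with divisor $-\RR$. The image of $W$ in $M|_{\RR}$ has dimension $\frac12\deg\RR$.
\end{proposition}

\begin{proof}
{\it Rationality.} The map $f'\mapsto\langle\,\cdot\,,f'\rangle$ sends the infinite-dimensional space $W$ to the finite-dimensional dual of $V/W$. So some $f'\neq0$ is orthogonal to all of $V$. By Serre duality, the formal sections $\sigma^*\!f'\,\Omega_1$ at $Q_1$ and $\sigma^*\!f'\,\sigma^*\Omega_1$ at $\sigma Q_1$ come from one element of $H^0(U,\omega\otimes M^{-1})$. Dividing it by $\sigma^*\!f'$, we get a rational section $\Omega$ with the expansions $\Omega_1$ and $\sigma^*\Omega_1$. In particular $\sigma^*\Omega=\Omega$.

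{\it The section $\Omega$ has no zeros.} Let $Z$ and $B$ be its divisors of zeros and of poles. They lie in $U$, and
\[
\deg B-\deg Z=4g-(2g_N-2)=2d.
\]
As $U$ is affine, $V\to M|_B$ is surjective. By the residue theorem, $\langle f,f'\rangle$ is minus the sum of the residues of $f\,\sigma^*\!f'\,\Omega$ at the points of $B$. This is a non-degenerate bilinear form on $M|_B$, for which the image $\overline W$ of $W$ is isotropic. Lemma \ref{W} gives
\[
\deg B-d\leq\dim\overline W\leq\tfrac12\deg B.
\]
So $\deg B\leq2d$. It follows that $Z=0$, $\deg B=2d$ and $\dim\overline W=d$. Moreover $\overline W$ has codimension $d$, so $W$ is its full inverse image. Thus
\begin{equation}\label{contains}
W\supset H^0(U,M(-B)).
\end{equation}

{\it We have $B\geq\RR$.} Let $r$ be a fixed point, with multiplicities $b$ in $B$ and $c$ in $\RR$. For $f\in V$, the invariant differential $f\,\sigma^*\!f\,\Omega$ is the pull-back of a differential $\eta_f$ on $N_K/\sigma$. If $f$ has order $j$ at $r$, then
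\[
2j-b=2\ord\eta_f+c,
\]
where the order of $\eta_f$ is taken at the image of $r$. In particular $b\equiv c\pmod2$.

Suppose that $b<c$. Then $j=\frac12(b+c)-1\geq b$. Choose $f\in H^0(U,M(-B))$ of order exactly $j$ at $r$, and of large order at the other fixed points. On $U/\sigma$, the differential $\eta_f$ has exactly one pole, and this pole is simple. So its residue at the image of $Q_1$ is non-zero. This residue is $q(f)$, which contradicts (\ref{contains}) and Lemma \ref{W}.

{\it Comparison of degrees.} Let $g'=\dim(1-\sigma)J$. The Hurwitz formula reads $2g_N=4g'+2-\deg\RR$, so that
\[
\deg B=2d=4(g-g')+\deg\RR .
\]
The homomorphism $v$ has finite kernel by (\ref{class}). It satisfies $\sigma v=-v$, so its image lies in $(1-\sigma)J$. Hence $g\leq g'$. Together with $B\geq\RR$, this gives $g=g'$ and $B=\RR$.
\end{proof}

\begin{lemma}\label{even}
Suppose that $\operatorname{char}k\neq2$. Then each fibre of $\pi$ contains an even number of fixed points of $\sigma$.
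\end{lemma}

\begin{proof}
Now $\RR$ is reduced. So $M|_{\RR}=\bigoplus_rM_r$, where $r$ runs through the fixed points, and $M_r$ is the $K$-line of rational sections of $L(z+\pi(r))$ on $X$. The residue form is diagonal and non-degenerate on this sum.

Consider the semilinear operator $T=\lambda(2e_1)\,T_{2p_1}^*$ on rational sections of $M$. Since $\lambda(2e_1)$ is invertible on $U$, it acts bijectively on $V$ and on each $M_r$. By (\ref{shift}) it maps $\psi_j$ to $\psi_{j+2}$. Therefore $\overline W$ is a submodule of $\bigoplus_rM_r$ over the skew polynomial ring $K[T]$.

Each $M_r$ is a simple module. An isomorphism $M_r\to M_{r'}$ is a non-zero rational section of $\PP(z,\pi(r')-\pi(r))$ whose divisor is invariant under $T_{2p_1}$. As $2p_1$ is generating, this divisor is zero, and so $\pi(r)=\pi(r')$.

It follows that $\overline W$ is the direct sum of its intersections with the spaces $\bigoplus_{\pi(r)=a}M_r$, for $a\in X$. Each intersection is isotropic, so it has at most half the dimension of the corresponding space. By Proposition \ref{key}, equality holds for every $a$. So each of these spaces has even dimension.
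\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
In view of Section \ref{s2}, we may start from a quadrisecant quadruple satisfying (A) and (B). Over an extension of $k$, we have found a smooth irreducible projective curve $N$, an involution $\sigma\neq1$ and a morphism $\pi:N\to X$ with
\[
\pi\sigma=-\pi,\qquad uv=2,\qquad\dim(1-\sigma)J=g.
\]
If $\operatorname{char}k\neq2$, Lemma \ref{even} also divides the fixed points of $\sigma$ into pairs on which $\pi$ is constant. All these data are defined over a finitely generated $k$-algebra, and the stated properties hold at a general $k$-point of its spectrum. So we may assume that they are defined over the original field $k$.

The map $v:X\to(1-\sigma)J$ is an isogeny. Since $uv=2$, it pulls back the canonical polarization of $J$ to $2\Theta$. This proves (2).

Let $\operatorname{char}k\neq2$, and glue each pair of fixed points to a node. The result is an irreducible Beauville curve $(N',\sigma)$ of arithmetic genus $g_N+\frac12\deg\RR=2g+1$. Let $(P,\Xi)$ be its Prym variety. The map $\pi$ factors through $\pi':N'\to X$, so $v$ lifts to
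\[
v':X\longrightarrow\Pic^0(N'),\qquad a\longmapsto\PP(a,\pi')^{-1}.
\]
As $\sigma v'=-v'$, this is an isogeny of $X$ onto $P$. The canonical polarization of $J$ pulls back to $2\Xi$ on $P$ and to $2\Theta$ on $X$. Hence $v'$ pulls back the polarization $\Xi$ to $\Theta$. Both are principal, so $v'$ is an isomorphism $(X,\Theta)\simeq(P,\Xi)$. This proves (1).
\end{proof}

\end{document}
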